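\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\tOh}{\tilde{O}}
\newcommand{\ted}{\mathsf{ted}}
\newcommand{\crs}{\mathsf{cr}}
\newcommand{\lev}{\mathsf{lev}}
\newcommand{\rad}{\mathsf{rad}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\dd}{\mathinner{.\,.}}

\title{Deterministic Tree Edit Distance:\\
Polylogarithmic Approximation in Near-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
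We give a deterministic algorithm that approximates the edit distance of two ordered labeled forests with $n$ nodes within a factor of $(\log n)^{O(1/\epsilon^2)}$ in $O(n^{1+\epsilon})$ time, for every fixed $\epsilon>0$. With other parameters, it is an $n^{o(1)}$-approximation running in $n^{1+o(1)}$ time. The best published deterministic ratio in near-linear time is $\tOh(\sqrt n)$ [Das, Gilbert, Hajiaghayi, Kociumaka, Saha, FOCS'25]. A polylogarithmic ratio was recently obtained by random sampling [Hu, Kociumaka, Nogler, Saha, 2026].

Within the same bounds, the algorithm solves a more general problem. It preprocesses any collection of trees so that the distance between any two subtrees can be approximated in $O(\log^2 n)$ time, and it finds an approximate nearest neighbor of every tree in the collection.

The main ingredient is a deterministic method for clustering pieces of forests. It compares pieces with a few artificial centers, which are assembled from smaller centers. The radii of these centers grow additively from one scale to the next, so a multiplicative loss is incurred only a constant number of times.
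\end{abstract}

\section{Introduction}

The \emph{tree edit distance} $\ted(\F,\G)$ of two rooted, ordered, labeled forests is the length of a shortest sequence of node deletions, insertions, and relabelings that turns $\F$ into $\G$~\cite{Sel77,Tai79}. It is the standard way to compare hierarchical data, such as structured documents, syntax trees, and RNA secondary structures. String edit distance is the special case in which every tree is a single node. The fastest published exact algorithm takes $\tOh(n^{(3+\omega)/2})$ time~\cite{NPSVXY25}, where $\omega$ is the matrix multiplication exponent. Large inputs therefore call for approximation.

In near-linear time, the approximation ratio stayed polynomial for a long time. Boroujeni, Ghodsi, Hajiaghayi, and Seddighin~\cite{BGHS19} achieved $O(\sqrt n)$. Das, Gilbert, Hajiaghayi, Kociumaka, and Saha~\cite{DGHKS25} gave a deterministic algorithm with ratio $O(\min(k\log n,\sqrt{n\log n}))$, where $k$ is the distance, and also made it dynamic. Hu, Kociumaka, Nogler, and Saha~\cite{HKNS26} then obtained a randomized $(\log n)^{O(1/\epsilon)}$-approximation in $O(n^{1+\epsilon})$ time.

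Randomness is central to the last algorithm and to the string algorithm~\cite{AKO10} that it extends. Both save time by examining a small sample of one input, and an adversary can put the edits outside any fixed sample. Even for strings, the best published deterministic ratio in near-linear time that we know of is $n^{1/3+o(1)}$~\cite{BES06}. This leads to the following question.

\begin{center}
\emph{Can tree edit distance be approximated within a polylogarithmic factor\\ in near-linear time without randomness?}
\end{center}

\paragraph*{Results.}
We show that it can. In the next two theorems, $\epsilon$ is any parameter with $(\log\log n/\log n)^{1/3}\le\epsilon\le1$, and all hidden constants are absolute.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm that, given forests $\F$ and $\G$ with $n$ nodes in total, runs in $n^{1+O(\epsilon)}$ time and returns a value between $\ted(\F,\G)$ and $(\log n)^{O(1/\epsilon^2)}\cdot\ted(\F,\G)$.
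\end{theorem}

For the smallest allowed $\epsilon$, both the ratio and the time per node are $2^{O((\log n)^{2/3}(\log\log n)^{1/3})}$. The algorithm clusters all pieces of its input at once, so it is not limited to one pair of forests.

\begin{theorem}\label{thm:oracle}
A collection of trees with $n$ nodes in total can be preprocessed deterministically in $n^{1+O(\epsilon)}$ time so that, given any two nodes, a $(\log n)^{O(1/\epsilon^2)}$-approximation of the tree edit distance between their subtrees is returned in $O(\log^2n)$ time. With the same total time and ratio, one can find an approximate nearest neighbor of every tree among the other trees of the collection.
\end{theorem}

Theorem~\ref{thm:main} lowers the deterministic ratio from $\tOh(\sqrt n)$ to polylogarithmic. Compared with~\cite{HKNS26}, the gains are determinism and the treatment of all pairs at once. Our exponent $O(1/\epsilon^2)$ is worse than their $O(1/\epsilon)$.

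There is also a consequence for forests that change over time.

\begin{corollary}\label{cor:dynamic}
For every fixed $\epsilon>0$, a deterministic algorithm maintains a polylogarithmic approximation of $\ted(\F,\G)$ in $O(n^{7/8+\epsilon})$ amortized time per update. Here $\F$ and $\G$ are initially empty, have at most $n$ nodes, and undergo polynomially many node edits.
\end{corollary}

Das et al.~\cite{DGHKS25} ask for update time $n^\epsilon$ with a ratio close to the static one. We do not reach that update time.

\paragraph*{Covers and Composite Centers.}
We construct \emph{covers}: families of low-diameter clusters in which every two close pieces share a cluster. Passing from covers of short pieces to covers of pieces twice as long naturally loses a polylogarithmic factor, and this cannot be repeated $\log n$ times. Our main step increases the length by a polynomial factor for a single polylogarithmic loss. Two further steps deal with the tree structure. One finds a decomposition that suits two close pieces simultaneously. The other reduces the $\Theta(n^4)$ possible pieces to a near-linear number of standard ones.

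\subsection*{Roadmap}
Section~\ref{sec:prelim} defines pieces, splits, and covers. Section~\ref{sec:overview} outlines the algorithm, and Section~\ref{sec:related} describes the earlier ideas on which it builds. Section~\ref{sec:refine} gives a refinement procedure and uses it to decompose close pieces consistently. Section~\ref{sec:standard} reduces arbitrary pieces to standard ones. Section~\ref{sec:centers} contains the main clustering step, and Section~\ref{sec:final} derives the results above.

\section{Preliminaries}\label{sec:prelim}

We write $[a\dd b)=\{a,\ldots,b-1\}$ and $[a\dd b]=\{a,\ldots,b\}$. Logarithms are binary, and a power of two may have a negative exponent. We use the word RAM and assume that labels can be compared in constant time.

\subsection{Parenthesis Strings}
A depth-first traversal represents each node by an opening and a closing parenthesis, both carrying its label. Let $S$ be the concatenation of these representations over all input forests. From now on $n=|S|$, and we assume that $n$ exceeds a sufficiently large absolute constant. We fix the power of two $\lambda$ with
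\[
\log^2n\le\lambda<2\log^2n .
\]
All sets that we build have size $n^{O(1)}$. The notation $\tOh$ hides a power of $\log n$ with an absolute exponent.

An \emph{arc} is the pair $(o,c)$ of positions of the two parentheses of a node. Two arcs are either nested or disjoint. \emph{Boundary} $p\in[0\dd n]$ lies just before position $p$. Its \emph{height} $H(p)$ is the number of arcs \emph{open} at $p$, that is, arcs with $o<p\le c$. For $p\le q$, put $\mu(p,q)=\min_{p\le r\le q}H(r)$. The open arcs form a stack in which $(o,c)$ has $H(o)$ arcs below it. This gives the following observation.

\begin{observation}\label{obs:stack}
Exactly $\mu(p,q)$ arcs satisfy $o<p$ and $c\ge q$. An arc that is open at some boundary in $[p\dd q]$ is one of them if and only if $H(o)<\mu(p,q)$.
\end{observation}

We build two standard deterministic data structures in $\tOh(n)$ time. A range tree on the points $(o,c)$ counts the arcs with $o$ and $c$ in given intervals in $\tOh(1)$ time. It also lists them by increasing or decreasing $o$, in $\tOh(1)$ time per arc. Naming by doubling~\cite{KMR72} gives any substring, in $\tOh(1)$ time, a name that depends only on the substring and determines it uniquely.

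\subsection{Pieces and Alignments}

\begin{definition}[Pieces]
A \emph{piece} is a pair $X=(I_1,I_2)$ of intervals $I_j=[a_j\dd b_j)$ with $0\le a_1\le b_1\le a_2\le b_2\le n$, called its \emph{sides}. Its \emph{size} is $|X|=|I_1|+|I_2|$, and its \emph{width} is $\max(|I_1|,|I_2|)$. An \emph{arc of $X$} is an arc with both ends in $I_1\cup I_2$. It is \emph{bridging} if it has one end in each side.
\end{definition}

Position or boundary $a_j+x$ of side $j$ has \emph{offset} $x$. A piece is \emph{$g$-aligned} if its four endpoints are multiples of $g$. We identify an interval $[a\dd b)$ with the piece $([a\dd b),[b\dd b))$. A set of pieces may contain several copies of one piece, which are treated as distinct elements.

\begin{definition}[Alignments]
An \emph{alignment} of pieces $X$ and $Y$ is an increasing partial injection from positions of $X$ to positions of $Y$ that preserves sides and characters. An arc of either piece is \emph{preserved} if its ends are matched with the ends of an arc of the other piece. The \emph{cost} is the number of unmatched positions and unpreserved arcs in both pieces. The minimum cost is denoted by $d(X,Y)$.
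\end{definition}

Consider an alignment $M$ of cost $\delta$ and a boundary $p$ of side $j$ of $X$. Let $\widehat M(p)$ be the boundary just after the image of the last matched position of that side before $p$. If there is no such position, let it be the start of side $j$ of $Y$. The map $\widehat M$ is monotone, and a matched position of the side precedes $p$ exactly when its image precedes $\widehat M(p)$. The offsets of $p$ and $\widehat M(p)$ differ by at most $\delta$, and so do the offsets of matched positions.

\begin{lemma}\label{lem:basic}
The following hold for all pieces $X=(I_1,I_2)$ and $Y=(J_1,J_2)$.
\begin{enumerate}[label=(\alph*)]
\item The function $d$ is a pseudometric, and $d(X,Y)\le2|X|+2|Y|$. Both $\sum_j\big||I_j|-|J_j|\big|$ and the difference between the numbers of bridging arcs are at most $d(X,Y)$.
\item We have $d(X,Y)\le2\sum_j|I_j\triangle J_j|$. In particular, moving each endpoint of a piece by at most $\Delta$ gives a piece at distance at most $8\Delta$.
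\item If $X$ and $Y$ are intervals representing forests $\F$ and $\G$, then $\ted(\F,\G)\le d(X,Y)\le6\,\ted(\F,\G)$.
\item Let $X'$ and $Y'$ be pieces whose corresponding sides lie within corresponding sides of $X$ and $Y$. If the offsets of their corresponding endpoints differ by at most $\Delta$, then $d(X',Y')\le9d(X,Y)+8\Delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Call positions and arcs \emph{elements}. An alignment induces a partial bijection of elements, and its cost counts the elements left out. Each element left out by a composition of two alignments can be charged to a distinct element left out by one of them. This proves the triangle inequality. The remaining statements are immediate.

(b) Match each position of $I_j\cap J_j$ with itself. Every unpreserved arc then has an unmatched end.

(c) Deleting the nodes of all unpreserved arcs makes the forests equal. Conversely, a shortest edit sequence touches at most $\ted(\F,\G)$ nodes of each forest. Matching the parentheses of the other nodes costs $3$ per touched node.

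(d) Map the endpoints of $X'$ by $\widehat M$ for an optimal alignment $M$. Restricting $M$ shows that the resulting piece is within $d(X,Y)$ of $X'$. By (b), it is within $8(d(X,Y)+\Delta)$ of $Y'$.
\end{proof}

\subsection{Splits}

\begin{definition}[Patterns and splits]
A \emph{pattern} $\pi$ with $m$ parts consists of a non-crossing perfect matching on $[1\dd2m]$ and a number $\sigma\in[1\dd2m)$. A \emph{$\pi$-split} of $X$ divides its first side into $\sigma$ consecutive \emph{segments} and its second side into $2m-\sigma$. Segments may be empty, and their endpoints are called \emph{cuts}. The matching pairs the segments into pieces $X_1,\ldots,X_m$, called \emph{parts}. An arc of $X$ is \emph{crossing} if it is not an arc of any part. We write $\crs(X)$ for the number of crossing arcs when the split is understood.
\end{definition}

The \emph{trivial} pattern has one part. Splitting every part further gives a split with a composed pattern, and the numbers of crossing arcs add up. A split is $g$-aligned if all its parts are.

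\begin{lemma}\label{lem:splits}
Let $\pi$ be a pattern with $m$ parts.
\begin{enumerate}[label=(\alph*)]
\item For any $\pi$-splits of $X$ and $Y$, we have $d(X,Y)\le\crs(X)+\crs(Y)+\sum_id(X_i,Y_i)$.
\item Let $\delta=d(X,Y)$. For every $\pi$-split of $X$, there is a $\pi$-split of $Y$ such that $\sum_id(X_i,Y_i)\le\delta$, $\crs(Y)\le\crs(X)+\delta$, and the offsets of corresponding cuts differ by at most $\delta$.
\item Moving each cut of a split of $X$ by at most $\Delta$ increases $\crs(X)$ by at most $2m\Delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), take the union of optimal alignments of the parts. For (b), take an optimal alignment $M$ and map the cuts between consecutive segments of each side by $\widehat M$. Then $M$ restricts to alignments of the parts of total cost at most $\delta$. Every crossing arc of $Y$ is either unpreserved or the image of a crossing arc of $X$. For (c), at most $2m\Delta$ positions change their segment.
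\end{proof}

\begin{lemma}\label{lem:clean}
Suppose that the sides of $X$ are partitioned into $k$ intervals in total, called \emph{cells}. Then $X$ has a split with at most $7k+1$ parts and no crossing arcs, in which each nonempty segment lies within a cell. It can be computed in $\tOh(k^2+1)$ time.
\end{lemma}

\begin{proof}
A \emph{bundle} is a nonempty set consisting of all arcs between two distinct cells. Bundles are the edges of an outerplanar graph on the cells, so there are at most $2k$ of them. The arcs of a bundle are nested. If $(o_1,c_1)$ is the outermost and $(o_2,c_2)$ the innermost, create the part $([o_1\dd o_2],[c_2\dd c_1])$.

Since arcs do not cross, an arc with one end in this part has both ends in it. If intervals of two such parts intersected, one of them would contain an end of an arc of the other bundle. That arc would then belong to both bundles, which is impossible. Hence these parts are disjoint.

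Removing them from the cells leaves at most $5k$ intervals. Each remaining arc lies within one cell and cannot enclose an end of an arc that leaves the cell. It therefore lies within one of these intervals. Make each interval a part, paired with an empty segment at its right end. Finally, add a part made of empty segments at $a_1$ and $b_2$, so that both sides have a segment. The resulting pattern is non-crossing. The range tree finds the extreme arcs for each pair of cells.
\end{proof}

\subsection{Covers}

\begin{definition}[Covers and clusterers]
A \emph{$(\theta,\alpha)$-cover} of a set $V$ of pieces is a family of subsets of $V$, called \emph{clusters}, with three properties:
\begin{enumerate}[label=(\roman*),nosep]
\item any $X,Y\in V$ with $d(X,Y)\le\theta$, possibly equal, lie in a common cluster;
\item every cluster has diameter at most $\alpha\theta$;
\item every piece lies in $O(\log n)$ clusters.
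\end{enumerate}
For $\alpha\ge1$, an \emph{$\alpha$-clusterer for width $\ell$} is a data structure that takes a set $V$ of pieces of width at most $\ell$ and a power of two $\theta$, and returns a $(\theta,\alpha)$-cover of $V$ in $\tOh(|V|(1+\theta))$ time.
\end{definition}

\begin{theorem}[Awerbuch, Berger, Cowen, and Peleg~\cite{ABCP98}]\label{thm:abcp}
Given an unweighted graph with $N$ vertices and $E$ edges, one can deterministically compute in $(N+E)\log^{O(1)}N$ time a family of vertex sets with the following properties. Every closed neighborhood of a vertex is contained in some set, two vertices of one set are at distance $O(\log N)$, and every vertex lies in $O(\log N)$ sets.
\end{theorem}

Applying this theorem to the incidence graph of pieces and clusters gives the following.

\begin{corollary}\label{cor:sparsify}
A family of total size $T$ that satisfies (i) and (ii) can be converted into a $(\theta,O(\alpha\log n))$-cover in $\tOh(T)$ time.
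\end{corollary}

\section{Technical Overview}\label{sec:overview}

A clusterer for width $n$ approximates the distance of two pieces: we find the least threshold at which they share a cluster. We build clusterers in $O(1/\epsilon^2)$ rounds. Each round multiplies the width by about $n^{\epsilon^2}$ and the ratio $\alpha$ by a polylogarithmic factor.

\paragraph{Standard pieces.}
For strings, it is enough to cluster windows whose lengths are powers of two and whose starts are multiples of the threshold $\theta$. For trees, we add pairs of windows centered at the two ends of an arc. Because arcs do not cross, there are still only $\tOh(n/\theta)$ such pieces. An arbitrary piece is described by standard pieces centered at its own arcs. An alignment may destroy any $\theta$ of these arcs, so the description has to list $\Theta(\theta)$ of them. This is why a clusterer may spend $\tOh(\theta)$ time per piece. We can afford it because the number of standard pieces falls in proportion to $\theta$.

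\paragraph{Composite centers.}
To cluster a set $V$, we split its members recursively until the parts are narrow enough for the previous clusterer. We then go back up and keep a small set of centers at each scale. The \emph{profile} of a piece lists the estimated distances from its parts to all centers of the scale below. We group pieces with similar profiles.

If a group involves few members of $V$, we hand those members to a much smaller recursive call. There can be only a few other groups. For each of them, we choose the best center for each part of one representative, and we join these centers into a new one. The distance from a member of the group to this center is about the \emph{sum} of the radii of its parts, plus an error proportional to the threshold. In particular, the old radii are not multiplied by a constant. We use the triangle inequality through a center only once, at the top.

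\paragraph{Common splits.}
Profiles are comparable only if close pieces are split at nearly the same offsets. For strings this is automatic. For trees, the cut on the right side depends on the arcs near the cut on the left side, and deleting one node can move it a long way. We therefore first group pieces whose height functions are uniformly close. Numbers of crossing arcs can be read off height functions, so a good split of one member serves the whole group.

\section{Related Works}\label{sec:related}

\paragraph{String Edit Distance:}
Building a metric on windows one scale at a time goes back to Ostrovsky and Rabani~\cite{OR07} and Andoni and Onak~\cite{AO12}. Andoni, Krauthgamer, and Onak~\cite{AKO10} reached a polylogarithmic ratio by letting losses add up over the scales. Routing dense windows through centers, and treating sparse windows separately, underlies the constant-factor algorithms of~\cite{CDGKS18,AN20}. A recent preprint~\cite{OAI26} states a $(1+\epsilon)$-approximation in $n^{1+o(1)}$ time. All these algorithms are randomized. Gorbachev~\cite{Gor26} poses deterministic constant-factor approximation in truly subquadratic time as an open problem; we do not resolve it.

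\paragraph{Tree Edit Distance:}
Akutsu, Fukagawa, and Takasu~\cite{AFT10} and Das et al.~\cite{DGHKS25} reduce trees to strings with a polynomial loss. Seddighin and Seddighin~\cite{SS22} obtain ratio $3+\epsilon$ in $O(n^{1.99})$ time. Our pieces are essentially the bi-intervals of~\cite{HKNS26}, which generalize the super-windows of~\cite{SS22} and the contexts used in~\cite{DGHKS25}. Lemma~\ref{lem:clean} is a variant of the decompositions in these papers. Charging separately for positions and arcs follows the literature on arc-annotated sequences~\cite{JLMZ02}.

\paragraph{Covers and Nearest Neighbors:}
Sparse covers and their construction by ball growing are due to Awerbuch and Peleg~\cite{AP90}; see also~\cite{ABCP98}. The potential function in Lemma~\ref{lem:refine} is adapted from Indyk's nearest neighbor structure for $\ell_\infty$~\cite{Ind01}. Alternating between dense clusters and recursive partitioning is also the principle of data-dependent hashing~\cite{AR15}.

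\section{Refinement and Common Splits}\label{sec:refine}

\subsection{Refining a Set by Many Tests}

A \emph{test} on a set $V$ gives each element a nonempty set of \emph{keys}. Two elements \emph{agree} if they share a key. They are \emph{linked} if a chain of $O(\lambda)$ agreements within $V$ joins them. We often use the following two tests.
\begin{itemize}
\item The \emph{numeric test} for a function $f$ at scale $\Delta>0$ gives $X$ the keys $\lfloor f(X)/\Delta\rfloor$ and $\lfloor f(X)/\Delta\rfloor+1$. Elements whose values differ by at most $\Delta$ agree. The values of linked elements differ by $O(\lambda\Delta)$.
\item A \emph{cover test} associates a piece $W(X)$ with each $X$. The keys of $X$ are the clusters containing $W(X)$ in a given $(\theta,\alpha)$-cover. If $d(W(X),W(Y))\le\theta$, then $X$ and $Y$ agree. If they are linked, then $d(W(X),W(Y))=O(\lambda\alpha\theta)$.
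\end{itemize}
In the next lemma, neither the output size nor the chain length depends on the number of tests.

\begin{lemma}[Refinement]\label{lem:refine}
Given $k\ge1$ tests on $V$, each with at most $\kappa$ keys per element, one can compute in $\tOh(|V|k\kappa)$ time subsets of $V$ of total size at most $2|V|$ with the following properties. Two elements that agree in every test lie in a common subset. Two elements of a common subset are linked in every test.
\end{lemma}

\begin{proof}
Assume $|V|\ge2$ and put $\eta=1/\log|V|$. Start with the family $\{V\}$ and process the tests in turn. For the current test, replace each set $U$ of the family as follows. Choose an element of $U$, and let $U_r$ be the ball of radius $r$ around it in the agreement graph induced on $U$. Write
\[
x_r=|U_r|,\qquad z_r=|U_{r+1}\setminus U_r|,\qquad y_r=|U\setminus U_{r+1}|.
\]
Find the least $r$ with $z_r\le\eta\min(x_r,y_r)$. Output $U_{r+1}$, delete $U_r$ from $U$, and repeat until $U$ is empty.

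Each smaller $r\ge1$ satisfies $x_{r+1}>(1+\eta)x_r$ or $y_{r-1}>(1+\eta)y_r$. Hence the chosen radius is $O(\eta^{-1}\log|V|)=O(\lambda)$, and the elements of an output set are linked. If two elements agree, then both belong to the set that is output when the first of them is deleted.

Let $x,y,z$ be the values at the chosen radius. We claim that
\[
(x+z)^{1+\eta}+(y+z)^{1+\eta}\le(x+y+z)^{1+\eta}.
\]
By symmetry, assume $x\le y$. Convexity and $z\le\eta x$ give
\[
(x+y+z)^{1+\eta}-(y+z)^{1+\eta}\ge(1+\eta)x\,(y+z)^\eta\ge(x+z)^{1+\eta}.
\]
Thus the sum of $|U|^{1+\eta}$ over the family never increases. The total size is therefore always at most $|V|^{1+\eta}=2|V|$.

For each key, keep a list of the remaining elements that have it. The search scans only the keys of elements of $U_r$, so it takes $\tOh(\kappa|U_{r+1}|)$ time. Summing over the output sets and the tests gives the time bound.
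\end{proof}

\subsection{Heights and Exact Equality}

For a piece $X$ with sides $[a_j\dd b_j)$ and for $x\ge0$, define
\[
h_{X,j}(x)=H(\min(a_j+x,b_j))-H(a_j),\qquad
\lev_j(X)=\{H(o)-H(a_j):(o,c)\text{ is bridging}\}.
\]
Bridging arcs are nested, and an arc nested between two of them is also bridging. Hence $\lev_j(X)$ is an interval of integers, which the range tree finds in $\tOh(1)$ time.

\begin{observation}\label{obs:heights}
Suppose that $d(X,Y)\le\theta$. Then $|h_{X,j}(x)-h_{Y,j}(x)|\le2\theta$ for all $x$. Moreover, either $\lev_j(X)$ and $\lev_j(Y)$ both have size at most $\theta$, or both are nonempty and their minima, as well as their maxima, differ by at most $2\theta$.
\end{observation}

\begin{proof}
Inserting or deleting one character of a side changes each value of its height function by at most $2$. This proves the first statement.

If an optimal alignment preserves no bridging arc, then both intervals have size at most $\theta$. Otherwise, take the outermost preserved bridging arc. In each piece, its level exceeds the minimum by at most $\theta$. Since $H(o)=H(c)-1$, this level is determined by the prefix of side $j$ before the end of the arc in that side. The two levels therefore differ by at most $\theta$. The innermost preserved bridging arc handles the maxima in the same way.
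\end{proof}

\begin{lemma}\label{lem:exact}
Any set $V$ of pieces can be partitioned into its classes of distance $0$ in $\tOh(|V|)$ time. In particular, there is a $16$-clusterer for width $2$.
\end{lemma}

\begin{proof}
The string of a side determines the arcs within that side. Given both strings, $\lev_1$ and $\lev_2$ determine the bridging arcs, and conversely. So it suffices to sort the pieces by the names of their sides and by these two intervals. The partition is a cover for every $\theta<1$. For width $2$ and $\theta\ge1$, one cluster suffices by Lemma~\ref{lem:basic}(a).
\end{proof}

\subsection{Splitting Close Pieces Consistently}

\begin{lemma}[Common splits]\label{lem:common}
Suppose that we have an $\alpha$-clusterer for an even width $\ell$. Let $w=\ell\lambda^r$ with $r\ge1$, let $Q$ be a set of $g$-aligned pieces of width at most $w$, and let $\theta$ be a power of two with $g-1<\theta\le w/\lambda^3$. In $\tOh(|Q|\lambda^r(1+\theta))$ time, one can compute sets $A\subseteq Q$ of total size at most $2|Q|$, a pattern $\pi_A$ with at most $29\lambda$ parts for each set, and a $g$-aligned $\pi_A$-split of each $X\in A$, such that:
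\begin{enumerate}[label=(\alph*)]
\item any two pieces at distance at most $\theta$ lie in a common set $A$;
\item each split has $O(\lambda^3\alpha\theta)$ crossing arcs and parts of width at most $3w/(4\lambda)$;
\item for $X,Y\in A$, the offsets of corresponding cuts differ by at most $d(X,Y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:refine} with the following tests, for each side $j$ and each $i\in[0\dd\lambda^r)$.
\begin{enumerate}
\item The numeric test for the length of side $j$, at scale $\theta$.
\item The numeric test for $h_{X,j}(i\ell)$, at scale $2\theta$.
\item The cover test for the interval at offsets $[i\ell\dd(i+1)\ell)$, clipped to side $j$. It uses a $(32\theta,\alpha)$-cover of these intervals from the clusterer.
\item A test for $\lev_j(X)$. It gives the key $\bot$ if $|\lev_j(X)|\le\theta$. If $\lev_j(X)$ is nonempty, it also gives the four pairs formed by a numeric key of its minimum and a numeric key of its maximum, at scale $2\theta$.
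\end{enumerate}
Pieces at distance at most $\theta$ agree in all tests, by Lemma~\ref{lem:basic}(a,d) and Observation~\ref{obs:heights}. This proves (a).

Consider two members of one set $A$. Their side lengths differ by $O(\lambda\theta)$. Their height functions differ by $O(\lambda\alpha\theta)$ everywhere: test 2 controls the heights at multiples of $\ell$, and test 3 with Observation~\ref{obs:heights} controls the changes in between. An agreement in test 4 implies $|\lev_j(X)\triangle\lev_j(Y)|\le8\theta$. So within $A$, this symmetric difference has size $O(\lambda\theta)$.

Choose $X^*\in A$ and divide its sides into at most $4\lambda$ cells of length at most $w/(2\lambda)$. Lemma~\ref{lem:clean} gives a pattern $\pi_A$ and a split of $X^*$ without crossing arcs, which we call the \emph{model split}. To split $X\in A$, round the model offsets down to multiples of $g$, clip them to the sides of $X$, and put the last cut of each side at its end. Property (c) follows from Lemma~\ref{lem:basic}(a). Each offset differs from its model by $O(\lambda\theta)$. Thus each segment has length at most $w/(2\lambda)+O(\lambda\theta)\le3w/(4\lambda)$.

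It remains to count crossing arcs. Take segments $[p\dd p')$ and $[q\dd q')$ of different parts, with $p'\le q$. If they lie in the same side, Observation~\ref{obs:stack} shows that the number of arcs between them is
\begin{equation}\label{eq:count}
\mu(p',q)-\mu(p,q)-\mu(p',q')+\mu(p,q').
\end{equation}
This expression depends only on the offsets and on the function $h_{X,j}$ of that side.

If the segments lie in different sides, the same formula holds with $\mu(x,y)$ replaced by the number of bridging arcs with $o<x$ and $c\ge y$. Bridging arcs are nested, so this number is $\min(f_1(x),f_2(y))$, where Observation~\ref{obs:stack} gives
\begin{align*}
f_1(x)&=|\{e\in\lev_1(X):e<\mu(x,b_1)-H(a_1)\}|,\\
f_2(y)&=|\{e\in\lev_2(X):e<\mu(a_2,y)-H(a_2)\}|.
\end{align*}
Height functions are $1$-Lipschitz. Hence, in both cases, the count differs by $O(\lambda\alpha\theta)$ from the count in the model split, which is $0$. Summing over the $O(\lambda^2)$ pairs of segments proves (b).
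\end{proof}

\section{Reduction to Standard Pieces}\label{sec:standard}

\begin{definition}[Standard pieces]
Let $\theta\in[1\dd n]$ be a power of two. A piece is \emph{standard at scale $\theta$} if it has one of the following forms, where $x,y\ge\theta$ are powers of two:
\begin{itemize}[nosep]
\item an interval $[p\dd p+x)$, where $p$ is a multiple of $\theta$;
\item a pair $([p-x\dd p+x),[q-y\dd q+y))$, where $p=\theta\lfloor o/\theta\rfloor$ and $q=\theta\lfloor c/\theta\rfloor$ for some arc $(o,c)$.
\end{itemize}
\end{definition}

The pairs $(\lfloor o/\theta\rfloor,\lfloor c/\theta\rfloor)$ form an outerplanar graph with loops, so there are $O(n/\theta)$ of them. Hence there are $\tOh(n/\theta)$ standard pieces at scale $\theta$. They are $\theta$-aligned and can be listed in $\tOh(n)$ time.

\begin{lemma}\label{lem:standard}
Suppose that, for every scale $\theta$, we have stored a $(32\theta,\alpha)$-cover of the standard pieces of width at most $w$. Then there is a $\lambda^3\alpha$-clusterer for width $w$.
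\end{lemma}

\begin{proof}
Consider a query $(V,\theta)$. For $\theta<1$, use Lemma~\ref{lem:exact}. For $\theta>n$, return one cluster. Otherwise, refine $V$ by the numeric tests for the two side lengths at scale $\theta$. We treat each resulting set $A$ separately. Let $\ell_j$ be the least length of side $j$ in $A$. All members of $A$ have side lengths $\ell_j+O(\lambda\theta)$.

\medskip\noindent\textbf{Cells.}
For each side $j$, we create intervals of offsets. Start at $x=101\theta$. While possible, take the largest power of two $y\ge\theta$ with $101y\le\min(x,\ell_j-x)$, create the cell $[x\dd x+y)$, and increase $x$ by $y$. Since $y>\min(x,\ell_j-x)/202$, there are $O(\log n)$ cells. They are contiguous and cover all but $202\theta$ offsets of $[0\dd\ell_j)$. Each cell $J$ is at distance at least $100|J|$ from both ends of its side.

For offset intervals $P$ and $P'$, write $X[P]$ and $X[P,P']$ for the corresponding interval and piece within $X$. We refine $A$ with one test for each pair of cells $J,J'$, where $J$ equals or precedes $J'$. The pair is \emph{close} if both cells lie in one side and the gap between them is at most $4(|J|+|J'|)$. Otherwise it is \emph{far}.

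\medskip\noindent\textbf{Close pairs.}
Let $y=\max(|J|,|J'|)$, and let $p$ be the start of $X[J]$ rounded down to a multiple of $\theta$. The standard piece $W(X)=[p\dd p+16y)$ contains both cells and lies within their side. Use the cover test for $W(X)$ with the stored cover.

\medskip\noindent\textbf{Far pairs.}
Let $E(X)$ list the arcs between $X[J]$ and $X[J']$, outermost first. For $e=(o,c)\in E(X)$, let $p$ and $q$ be its ends rounded down to multiples of $\theta$, and put
\[
W_e(X)=\big([p-2|J|\dd p+2|J|),\ [q-2|J'|\dd q+2|J'|)\big).
\]
Each side of $W_e(X)$ contains its cell and extends beyond it by at most three cell lengths. The two sides are therefore disjoint and lie within the sides of $X$, so $W_e(X)$ is a standard piece of width at most $w$.

Give $X$ the key $\bot$ if $|E(X)|\le5\theta$. In addition, for each of the first $5\theta+1$ arcs $e=(o,c)$ of $E(X)$, give $X$ all triples formed by a stored cluster containing $W_e(X)$, a numeric key of the offset of $o$, and a numeric key of the offset of $c$. Both numeric keys use scale $\theta$.

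\medskip\noindent\textbf{Close pieces stay together.}
Let $X,Y\in A$ have an alignment of cost at most $\theta$. For a close pair of cells, Lemma~\ref{lem:basic}(d) gives $d(W(X),W(Y))\le17\theta$, so $X$ and $Y$ agree.

For a far pair, call an arc of $E(X)$ or $E(Y)$ \emph{shared} if it is preserved and its partner belongs to the other list. An arc that is not shared is either unpreserved or has an end among the first or last $\theta$ positions of a cell. Each list thus has at most $5\theta$ arcs that are not shared. If no arc is shared, both pieces have the key $\bot$. Otherwise, the first shared arcs $e\in E(X)$ and $e'\in E(Y)$ are partners, and each is among the first $5\theta+1$ of its list. The offsets of their ends differ by at most $\theta$. Lemma~\ref{lem:basic}(d) with $\Delta=2\theta$ gives $d(W_e(X),W_{e'}(Y))\le25\theta$. So $X$ and $Y$ agree again.

\medskip\noindent\textbf{The resulting sets have small diameter.}
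Let $X$ and $Y$ be linked in all tests. We first show that
\begin{equation}\label{eq:cells}
d(X[P,P'],Y[P,P'])=O(\lambda\alpha\theta)
\end{equation}
whenever $P$ precedes $P'$ and each lies within a cell. If the two cells form a close pair, this follows by applying Lemma~\ref{lem:basic}(d) to $W(X)$ and $W(Y)$.

For a far pair $J,J'$, Lemma~\ref{lem:basic}(d) lets us assume $P=J$ and $P'=J'$. If two pieces $U$ and $U'$ share a triple, then their standard pieces are within $32\alpha\theta$, and the offsets of the cells in these standard pieces differ by at most $3\theta$. Hence $d(U[J,J'],U'[J,J'])=O(\alpha\theta)$. This proves~\eqref{eq:cells} if the chain from $X$ to $Y$ does not use $\bot$.

If the chain does use $\bot$, its portion before the first such use shows that $X[J,J']$ is within $O(\lambda\alpha\theta)$ of a piece with at most $5\theta$ bridging arcs. Thus $|E(X)|=O(\lambda\alpha\theta)$ by Lemma~\ref{lem:basic}(a), and likewise for $Y$. Now align $X[J]$ with $Y[J]$ and $X[J']$ with $Y[J']$ separately, using the close pairs $J,J$ and $J',J'$, and pay for all bridging arcs. This proves~\eqref{eq:cells}.

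Trim $X$ and $Y$ to the union of the cells, which moves each by $O(\lambda\theta)$. Split the trimmed $X$ by Lemma~\ref{lem:clean}, and split the trimmed $Y$ at the same offsets. There are $O(\log n)$ parts, and~\eqref{eq:cells} bounds the distance between corresponding parts. If $P$ and $P'$ are nonempty segments of different parts, then $X[P,P']$ has no bridging arcs. So $Y[P,P']$ has $O(\lambda\alpha\theta)$ of them, by~\eqref{eq:cells}. Lemma~\ref{lem:splits}(a) now gives
\[
d(X,Y)=O(\log^2n\cdot\lambda\alpha\theta)=O(\lambda^2\alpha\theta).
\]

We used $O(\log^2n)$ tests with $O(\theta\log n)$ keys per piece, so the time is $\tOh(|V|\theta)$. Corollary~\ref{cor:sparsify} turns the resulting sets into a $(\theta,\lambda^3\alpha)$-cover.
\end{proof}

\section{Covers via Composite Centers}\label{sec:centers}

Throughout this section, we have an $\alpha$-clusterer for an even width $\ell$. We fix integers $1\le s\le\log n$ and $D\ge2$ and a power of two $t\ge1$. Put
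\[
K=\lambda^{3s},\qquad \tau=t/K,\qquad g=\lceil t/K^2\rceil,\qquad R=\lambda^4\alpha t,\qquad w_r=\ell\lambda^r .
\]
We assume $\alpha,D,t\le n^{O(1)}$ and $K\le D^{O(1)}$. Note that $g$ is a power of two, and rounding down to a multiple of $g$ moves an integer by less than $\tau/K$.

\begin{lemma}\label{lem:step}
Let $V$ be a set of $g$-aligned pieces of width at most $w_s$. In $|V|\cdot t\cdot(\alpha DK)^{O(1)}$ time, one can compute \emph{final} and \emph{small} subsets of $V$ such that:
\begin{enumerate}[label=(\alph*)]
\item any $X,Y\in V$ with $d(X,Y)\le t$ lie in a common final or small set;
\item each final set has diameter at most $2R$;
\item each small set has size at most $|V|/D$, and their total size is $K^{O(1)}|V|$.
\end{enumerate}
\end{lemma}

We prove this lemma in the next three subsections. First we record what it implies.

\begin{corollary}\label{cor:cover}
A $(t,\lambda^5\alpha)$-cover of $V$ can be computed in $|V|\cdot t\cdot(\alpha D)^{O(1)}K^{O(1+\log_Dn)}$ time.
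\end{corollary}

\begin{proof}
Apply Lemma~\ref{lem:step} and recurse on every nonempty small set. The sets at depth $i$ have size at most $|V|/D^i$ and total size $K^{O(i)}|V|$. In particular, the depth is at most $\log_D|V|$. Every pair at distance at most $t$ therefore ends up in a common final set. Apply Corollary~\ref{cor:sparsify} to all final sets.
\end{proof}

\subsection{Decomposing the Pieces}

We build sets $Q_s,Q_{s-1},\ldots,Q_0$ of $g$-aligned pieces, where the members of $Q_r$ have width at most $w_r$. Each member has an \emph{owner} in $V$. Initially, $Q_s=V$ and each piece owns itself. Let $\Theta$ be the set of powers of two between $\tau$ and $4t$, inclusive.

For $r=s,\ldots,1$ and each $\theta\in\Theta$ with $\theta\le w_r/\lambda^3$, apply Lemma~\ref{lem:common} to $Q_r$. We call the resulting sets the \emph{$(r,\theta)$-groups}. For each group and each member $X$, insert into $Q_{r-1}$ all parts $X_i$ of its split and all their \emph{variants}. A variant of $X_i$ is a $\lceil\theta/\lambda^3\rceil$-aligned piece whose endpoints are within $3\theta$ of those of $X_i$. The inserted pieces inherit the owner of $X$.

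Variants are $g$-aligned because $\theta/\lambda^3\ge t/K^2$. Their width is at most $3w_r/(4\lambda)+6\theta\le w_{r-1}$. Each part has at most $(6\lambda^3+1)^4$ variants, and $|\Theta|\le\lambda$. Thus $|Q_{r-1}|\le\lambda^{O(1)}|Q_r|$, and so
\begin{equation}\label{eq:size}
|Q_r|\le K^{O(1)}|V|\qquad\text{for all }r.
\end{equation}

\begin{claim}\label{clm:descent}
Let $X$ and $Y$ belong to one $(r,\theta)$-group, with $\delta=d(X,Y)\le\theta$. Then $d(X_i,Y_i)\le17\theta$ for every $i$. Moreover, there are variants $Y'_i$ of $Y_i$ with $\sum_id(X_i,Y'_i)\le\delta+\theta/(2\lambda)$.
\end{claim}

\begin{proof}
The first statement follows from Lemmas~\ref{lem:common}(c) and~\ref{lem:basic}(d). For the second, transfer the split of $X$ to $Y$ by Lemma~\ref{lem:splits}(b). The transferred cuts are within $2\delta$ of the cuts that the group gives $Y$. Round them down to multiples of $\lceil\theta/\lambda^3\rceil$, which moves each by less than $\theta/\lambda^3$. The resulting pieces are variants. Their total distance from the pieces $X_i$ is at most $\delta+29\lambda\cdot8\theta/\lambda^3\le\delta+\theta/(2\lambda)$.
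\end{proof}

\subsection{Constructing and Evaluating Centers}

We now process $r=0,1,\ldots,s$ in this order. Stage $r$ chooses a set $\Z_r$ of centers and computes a value $\varphi_Z(X)$ for all $Z\in\Z_r$ and $X\in Q_r$. We describe the evaluation first and the choice of centers afterwards.

\paragraph{The graph.}
We keep a weighted undirected graph $\Gamma$ that only grows. Its vertices are pieces of width at most $\ell$, and every edge weighs at least the distance $d$ between its ends. It contains an empty piece $\varnothing$, which is joined to each vertex $U$ by an edge of weight $2|U|$.

For a piece $X$, let $X^\circ$ be obtained by truncating each side to its first $\ell$ positions. For a vertex $z$, define
\[
\rho(z,X)=\operatorname{dist}_\Gamma(z,X^\circ)+2(|X|-|X^\circ|),
\]
which is infinite if $X^\circ$ is not a vertex. Lemma~\ref{lem:basic} gives $\rho(z,X)\ge d(z,X)$.

\paragraph{Centers.}
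A \emph{center} $Z$ consists of a pattern $\Pi$ with $k\le K$ parts and vertices $z_1,\ldots,z_k$ of $\Gamma$, called its \emph{leaves}. Giving each segment of $\Pi$ the length of the corresponding side of its leaf defines a \emph{reference offset} for each cut. A $\Pi$-split of $X$ is \emph{admissible} if it is $g$-aligned and every cut is within $R$ of its reference offset. The \emph{value} of a $\Pi$-split is
\[
\crs(X)+\sum_i\rho(z_i,X_i).
\]
By Lemma~\ref{lem:basic}(a), every cut of a split of value $v$ is within $v$ of its reference offset. So a $g$-aligned split of value at most $R$ is admissible. We define $\varphi_Z(X)$ as the minimum of $R$ and the values of all admissible splits.

\paragraph{Evaluation.}
Once $\Z_r$ is chosen, we enumerate for each $Z\in\Z_r$ and $X\in Q_r$ all candidates for a part of an admissible split. Each cut has at most $2R/g+1=(\alpha K)^{O(1)}$ possible locations, so there are $(\alpha K)^{O(1)}$ candidates. Let $W$ be the set of the truncations of all candidates, and add these to $\Gamma$.

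Join each class of distance $0$ in $W$ by a star of weight $0$. For $\theta=1,2,4,\ldots,2^{11}t$, compute a $(\theta,\alpha)$-cover of $W$ and join each cluster by a star with edges of weight $\alpha\theta$. Afterwards,
\begin{equation}\label{eq:graph}
\operatorname{dist}_\Gamma(U,U')\le4\alpha\,d(U,U')\qquad\text{for }U,U'\in W\text{ with }d(U,U')\le2^{11}t .
\end{equation}

Run Dijkstra's algorithm from every leaf, and compute all values $\varphi_Z(X)$ of stage $r$ in this graph. Each takes $(\alpha K)^{O(1)}$ time by dynamic programming, as follows. The number $\crs(X)$ equals the number of arcs of $X$ minus the numbers of arcs of the parts. Hence the value of a split is a constant plus one term per part. View $\Pi$ as a balanced word, and treat the end of the first side and the start of the second as one fixed cut. Decompose the word recursively as $(w')w''$. For each of the $O(K)$ resulting subwords, store the optimum for all locations of its two extreme cuts. A transition involves five cuts.

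\begin{claim}\label{clm:lipschitz}
If $Z\in\Z_r$ and $X,Y\in Q_r$ satisfy $\delta=d(X,Y)\le68t$, then $|\varphi_Z(X)-\varphi_Z(Y)|\le600\alpha(\delta+\tau)$.
\end{claim}

\begin{proof}
By symmetry, it suffices to bound $\varphi_Z(Y)$ from above. Since $\varphi_Z(Y)\le R$, we may assume $\varphi_Z(X)+\delta+\tau<R$. Take an optimal admissible split of $X$, transfer it to $Y$ by Lemma~\ref{lem:splits}(b), and round the cuts down to multiples of $g$. As $Y$ is $g$-aligned, this is a split of $Y$. Its cuts are within $\varphi_Z(X)+\delta+\tau$ of their reference offsets, so it is admissible. It has at most $K$ parts, and each cut moved by less than $\tau/K$. Hence
\[
\crs(Y)\le\crs(X)+\delta+2\tau\qquad\text{and}\qquad\sum_id(X_i,Y_i)\le\delta+8\tau\le76t .
\]
Put $\delta_i=d(X_i,Y_i)$. By Lemma~\ref{lem:basic}(a,d), we have $d(X_i^\circ,Y_i^\circ)\le17\delta_i\le2^{11}t$, and the numbers of truncated positions differ by at most $\delta_i$. So~\eqref{eq:graph} gives $\rho(z_i,Y_i)\le\rho(z_i,X_i)+70\alpha\delta_i$. Summing over $i$ proves the claim.
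\end{proof}

\paragraph{Choosing the centers.}
Every $\Z_r$ contains the center with the trivial pattern and the leaf $\varnothing$. It satisfies $\varphi_Z(X)\le2|X|$. For $X\in Q_r$, define
\[
\rad_r(X)=\min_{Z\in\Z_r}\varphi_Z(X).
\]
The other centers come from subsets of $Q_r$ that we call \emph{classes}. If the members of a class have at most $|V|/D$ distinct owners, we output these owners as a small set. Otherwise the class is \emph{frequent} and contributes one center.
\begin{itemize}
\item \textbf{Stage $0$.} For each $\theta\in\Theta$, the classes are the clusters of a $(\theta,\alpha)$-cover of $Q_0$. For a frequent class, choose a member $z$ and add to $\Gamma$ an edge of weight $\alpha\theta$ from $z$ to every member. The new center $Z$ has the trivial pattern and the leaf $z$. Thus $\varphi_Z(X)\le\alpha\theta$ for each member $X$.
\item \textbf{Stage $r\ge1$.} For each $(r,\theta)$-group $A$, apply Lemma~\ref{lem:refine} with the numeric tests for the functions $X\mapsto\varphi_{Z'}(X_i)$ at scale $2^{14}\alpha\theta$. Here $Z'$ ranges over $\Z_{r-1}$, and $i$ ranges over the $m$ parts of $\pi_A$. The resulting sets are the classes. For a frequent class, choose a member $X^*$, and choose centers $Z_i\in\Z_{r-1}$ with $\varphi_{Z_i}(X^*_i)=\rad_{r-1}(X^*_i)$. The new center $Z$ is obtained by substituting $Z_1,\ldots,Z_m$ for the parts of $\pi_A$.
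\end{itemize}
A center of stage $r$ has at most $(29\lambda)^r\le K$ leaves, as required.

\begin{claim}\label{clm:additive}
If $r\ge1$ and $X$ belongs to a frequent class of an $(r,\theta)$-group, then
\[
\rad_r(X)\le\sum_i\rad_{r-1}(X_i)+O(\lambda^3\alpha\theta).
\]
\end{claim}

\begin{proof}
Let $Z$ be the center of the class. We first show that
\begin{equation}\label{eq:compose}
\varphi_Z(X)\le\crs(X)+\sum_i\varphi_{Z_i}(X_i).
\end{equation}
This is clear if the right-hand side is at least $R$. Otherwise, each $\varphi_{Z_i}(X_i)$ is attained by a split, and we compose these splits with the split of $X$. Distances in $\Gamma$ have not increased since stage $r-1$. So the value of the composed split is at most the right-hand side. In particular, this split is admissible.

The pieces $X$ and $X^*$ are linked in all numeric tests. Hence $\varphi_{Z'}(X_i)$ and $\varphi_{Z'}(X^*_i)$ differ by $O(\lambda\alpha\theta)$ for every $Z'\in\Z_{r-1}$. It follows that
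\[
\varphi_{Z_i}(X_i)\le\rad_{r-1}(X^*_i)+O(\lambda\alpha\theta)\le\rad_{r-1}(X_i)+O(\lambda\alpha\theta).
\]
Substitute this into~\eqref{eq:compose}, and use $m\le29\lambda$ and Lemma~\ref{lem:common}(b).
\end{proof}

\subsection{Radius Analysis}

Let $\beta=C\lambda^3\alpha$ for a sufficiently large absolute constant $C$, and put $L_r=(r+1)(1+1/\lambda)^r\beta$. Since $s\le\log n\le\sqrt\lambda$, we have $(1+1/\lambda)^s\le2$.

\begin{claim}\label{clm:invariant}
Let $X,Y\in Q_r$, and suppose that $\hat\delta=d(X,Y)+\lambda^{2r}\tau$ is at most $2t(1+1/\lambda)^{s-r}$. Then the owners of $X$ and $Y$ lie in a common small set, or $\rad_r(X)\le L_r\hat\delta$.
\end{claim}

\begin{proof}
We use induction on $r$, and assume that the owners lie in no common small set. Every class containing both $X$ and $Y$ is then frequent. Let $\delta=d(X,Y)\le4t$, and let $\theta$ be the least element of $\Theta$ with $\theta\ge\delta$. Then $\theta\le2\delta+\tau\le2\hat\delta$.

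If $r=0$, then $X$ and $Y$ share a class for the threshold $\theta$. So $\rad_0(X)\le\alpha\theta\le\beta\hat\delta$. If $r\ge1$ and $\theta>w_r/\lambda^3$, the empty center gives $\rad_r(X)\le2|X|\le4w_r\le4\lambda^3\theta\le\beta\hat\delta$.

In the remaining case, $X$ and $Y$ share an $(r,\theta)$-group. By Claims~\ref{clm:descent} and~\ref{clm:lipschitz}, for all $i$ and $Z'\in\Z_{r-1}$,
\[
|\varphi_{Z'}(X_i)-\varphi_{Z'}(Y_i)|\le600\alpha(17\theta+\tau)\le2^{14}\alpha\theta .
\]
Hence they also share a class of this group, and Claim~\ref{clm:additive} applies to $X$.

Take the variants $Y'_i$ from Claim~\ref{clm:descent}, and put $\hat\delta_i=d(X_i,Y'_i)+\lambda^{2r-2}\tau$. Then
\[
\sum_i\hat\delta_i\le\delta+\frac{2\delta+\tau}{2\lambda}+29\lambda^{2r-1}\tau\le(1+1/\lambda)\hat\delta .
\]
In particular, each pair $X_i,Y'_i\in Q_{r-1}$ satisfies the hypothesis for $r-1$. Its owners are those of $X$ and $Y$. By induction, $\rad_{r-1}(X_i)\le L_{r-1}\hat\delta_i$. Claim~\ref{clm:additive} now gives
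\[
\rad_r(X)\le(1+1/\lambda)L_{r-1}\hat\delta+\beta\hat\delta\le L_r\hat\delta .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:step}]
For each $Z\in\Z_s$, output the final set $\{X\in V:\varphi_Z(X)<R\}$. Two members of this set have splits with the same pattern and with values below $R$. Since $d(X_i,Y_i)\le\rho(z_i,X_i)+\rho(z_i,Y_i)$, Lemma~\ref{lem:splits}(a) proves (b).

For (a), suppose that $d(X,Y)\le t$ and that no small set contains both pieces. We have $\lambda^{2s}\tau\le t$, so Claim~\ref{clm:invariant} gives a center $Z\in\Z_s$ with
\[
\varphi_Z(X)\le2tL_s=O(s\lambda^3\alpha t)=O(\lambda^{3.5}\alpha t).
\]
By Claim~\ref{clm:lipschitz}, $\varphi_Z(Y)\le\varphi_Z(X)+1200\alpha t$. Both values are below $R=\lambda^4\alpha t$, so $X$ and $Y$ share a final set.

The classes of stage $r$ have total size $O(|\Theta|\,|Q_r|\log n)$, which is $K^{O(1)}|V|$ by~\eqref{eq:size}. This proves (c). A frequent class has more than $|V|/D$ members, so also $|\Z_r|\le DK^{O(1)}$. Consequently, $\Gamma$ has size $|V|(\alpha DK)^{O(1)}$. All refinements, shortest-path computations, and dynamic programs take $|V|(\alpha DK)^{O(1)}$ time. The clusterer receives $|V|(\alpha DK)^{O(1)}$ pieces in total, always with thresholds $O(t)$. This gives the stated running time.
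\end{proof}

\section{Deterministic Approximation of Tree Edit Distance}\label{sec:final}

\subsection{Static Algorithm and Distance Oracle}

\begin{theorem}\label{thm:clusterer}
For $(\log\log n/\log n)^{1/3}\le\epsilon\le1$, a $(\log n)^{O(1/\epsilon^2)}$-clusterer for width $n$ can be built deterministically in $n^{1+O(\epsilon)}$ time.
\end{theorem}

\begin{proof}
Set $s=\lceil\epsilon^2\log_\lambda n\rceil$, $D=\lceil n^\epsilon\rceil$, and $h=\lceil1/\epsilon^2\rceil$. For $j=0,\ldots,h$, we build an $\alpha_j$-clusterer for width $\ell_j$, where
\[
\alpha_j=16\lambda^{8j}\qquad\text{and}\qquad\ell_j=2\lambda^{sj}.
\]
Lemma~\ref{lem:exact} handles $j=0$. To pass from $j$ to $j+1$, consider each scale $\theta$. Apply Corollary~\ref{cor:cover} with $t=32\theta$ to the set $V$ of standard pieces of width at most $\ell_{j+1}$. These pieces are $g$-aligned because $g=\lceil32\theta/K^2\rceil$ divides $\theta$. We obtain $(32\theta,\lambda^5\alpha_j)$-covers, and Lemma~\ref{lem:standard} turns them into the next clusterer. This clusterer only consults the stored covers, so its query time does not grow with $j$. At the end, $\ell_h\ge n$.

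The lower bound on $\epsilon$ gives $\lambda=n^{O(\epsilon^3)}$. Therefore,
\[
K\le\lambda^3n^{3\epsilon^2}=n^{O(\epsilon^2)},\qquad
K^{O(1+\log_Dn)}=n^{O(\epsilon)},\qquad
\alpha_h=(\log n)^{O(1/\epsilon^2)}=n^{O(\epsilon)} .
\]
In particular, the assumptions of Section~\ref{sec:centers} hold. Every call has $|V|\cdot t=\tOh(n)$ and thus takes $n^{1+O(\epsilon)}$ time. There are $O(h\log n)$ calls.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:oracle}]
Build the $\alpha$-clusterer of Theorem~\ref{thm:clusterer}. Consider the intervals of $S$ that represent subtrees. For Theorem~\ref{thm:main}, add the two intervals that represent $\F$ and $\G$. Compute their classes of distance $0$ by Lemma~\ref{lem:exact}.

For each power of two $\theta\in[1\dd8n]$, round each interval $X=[o\dd c]$ to $X^\theta=[\theta\lfloor o/\theta\rfloor\dd\theta\lfloor c/\theta\rfloor)$. Then $d(X,X^\theta)\le4\theta$. By outerplanarity, there are $O(n/\theta)$ distinct rounded intervals. So the clusterer gives a $(16\theta,\alpha)$-cover of them in $\tOh(n)$ time. For each $X$ and $\theta$, store the sorted list of clusters containing $X^\theta$.

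To answer a query $X,Y$, return $0$ if $d(X,Y)=0$. Otherwise, find the least $\theta$ for which $X^\theta$ and $Y^\theta$ share a cluster, and return $(16\alpha+8)\theta$. Such a $\theta$ exists because all distances are at most $4n$, and it is found in $O(\log^2n)$ time. The answer is at least $d(X,Y)$.

We also have $\theta\le d(X,Y)$. This is clear for $\theta=1$. For larger $\theta$, the failure at $\theta/2$ gives $d(X,Y)>8\theta-4\theta$. By Lemma~\ref{lem:basic}(c), the answer is therefore an $O(\alpha)$-approximation of the tree edit distance.

For nearest neighbors, record in each class of distance $0$ and in each cluster up to two distinct input trees represented there. For a given tree, return another recorded tree from its class if there is one. Otherwise, return one from a cluster with the least possible $\theta$. The same two inequalities show that it is an $O(\alpha)$-approximate nearest neighbor.
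\end{proof}

\subsection{Dynamic Approximation}

We use the following result only for Corollary~\ref{cor:dynamic}.

\begin{theorem}[Hu, Kociumaka, Nogler, and Saha~\cite{HKNS26}]\label{thm:hkns}
Given a threshold $k$ and a size bound $n$, a deterministic algorithm maintains two initially empty forests under polynomially many node edits in $\tOh(k^7)$ amortized time per update. After each update, it reports their tree edit distance or states that the distance exceeds $k$.
\end{theorem}

\begin{proof}[Proof of Corollary~\ref{cor:dynamic}]
Run Theorem~\ref{thm:hkns} with $k=\lceil n^{1/8}\rceil$. In addition, after every $k$ updates, compute an $\alpha$-approximation $a$ in $O(n^{1+\epsilon})$ time by Theorem~\ref{thm:main}. Initially $a=0$. Report the exact distance when it is available, and report $a+k$ otherwise. In the second case, $\ted(\F,\G)>k$, and the distance has changed by at most $k$ since $a$ was computed. Hence
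\[
\ted(\F,\G)\le a+k\le\alpha(\ted(\F,\G)+k)+k\le(2\alpha+1)\,\ted(\F,\G).
\]
The amortized update time is $\tOh(k^7)+O(n^{1+\epsilon}/k)=O(n^{7/8+\epsilon})$.
\end{proof}

\end{document}
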